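\documentclass[12pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\bC}{\mathbb C}
\newcommand{\vf}{\varphi}
\newcommand{\vt}{\vartheta}
\newcommand{\oneb}{\bar 1}
\newcommand{\Db}{\overline{\Delta}}
\DeclareMathOperator{\im}{Im}

\begin{document}
\title[A global normal form for embeddable CR structures]{A Global Normal Form for Embeddable CR Structures on the Three-Sphere and on Circle Bundles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Near the standard CR $3$-sphere, embeddability is known to be a linear condition on spherical harmonics, up to a change of coordinates. We obtain such a characterization with no smallness or convexity assumption: a strictly pseudoconvex CR structure on $S^3$ is embeddable if and only if it is diffeomorphic to one whose coefficients satisfy a Burns-Epstein type condition. This follows from a Riemann mapping theorem, which says that every Stein domain bounded by $S^3$ is the image of the ball under a homeomorphism that is holomorphic on each line through the origin. We also characterize all embeddable CR structures on circle bundles of large degree over surfaces of any genus. The main tool is a theorem that extends a single holomorphic disc to a fibration of the whole filling by discs.
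\end{abstract}

\maketitle

\section{Introduction and Main Results}

A compact CR manifold is called \emph{embeddable} if it has a CR embedding into some $\bC^N$. Compact strictly pseudoconvex CR manifolds of dimension at least five always have this property \cite{BdM}. In dimension three it fails for Rossi's spheres \cite{Rossi}, and indeed for generic structures \cite{BE}. One would therefore like to describe the embeddable structures, beginning with those on $S^3$. Near the standard sphere this was achieved by Burns and Epstein \cite{BE}, Lempert \cite{Lempert92,Lempert94} and Bland \cite{Bland}, and the description was completed by the smooth slice theorem of Curry and Ebenfelt \cite{CE}. Epstein \cite{Epstein} studied small deformations of circle bundles, and Bland and Duchamp \cite{BD11} constructed local slices at arbitrary embeddable structures. Away from the perturbative range, the normal form was known for boundaries of strongly convex or strongly linearly convex domains, where it comes from Lempert's extremal discs \cite{Lempert81,BD91,Lempert92,Bland}.

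In this paper we describe all embeddable CR structures on $S^3$. As in \cite{CE}, a strictly pseudoconvex CR structure on a $3$-manifold is a contact distribution $H$ together with a complex structure on $H$, and all data are smooth. On the unit sphere in $\bC^2$ we use the frame
\[
Z_1=\bar w\,\partial_z-\bar z\,\partial_w,\qquad Z_{\oneb}=\overline{Z_1},\qquad
T=i(z\partial_z+w\partial_w-\bar z\partial_{\bar z}-\bar w\partial_{\bar w}).
\]
We write $f_{p,q}$ for the component of a function $f$ in the spherical harmonics of bidegree $(p,q)$. Thus $Tf_{p,q}=i(p-q)f_{p,q}$. The local result \cite[Corollary 1.4]{CE} implies that a small deformation of the standard sphere is embeddable exactly when a contact diffeomorphism brings its $(1,0)$-space to the span of $Z_1+\vf Z_{\oneb}$, with $\vf_{p,q}=0$ for $q<p+4$. This is the \emph{Burns-Epstein condition}. Our main result is that, with one more coefficient, the same description holds globally.

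\begin{theorem}\label{thm:main}
A strictly pseudoconvex CR structure on $S^3$ is embeddable if and only if, after a diffeomorphism of $S^3$, its $(1,0)$-space is spanned by
\begin{equation}\label{eq:frame}
Z_1+\vf Z_{\oneb}+\psi T,
\end{equation}
where $\vf,\psi\in C^\infty(S^3,\bC)$, $|\vf|<1$, and
\begin{equation}\label{eq:BE}
\vf_{p,q}=0\ \text{ for } q<p+4,\qquad \psi_{p,q}=0\ \text{ for } q<p+2 .
\end{equation}
In the embeddable case one can also arrange that $\vf_{p,p+4}=0$ for all $p$.
\end{theorem}

The sufficiency of \eqref{eq:BE} is essentially due to Lempert \cite{Lempert92} and Bland \cite{Bland}: the condition allows the CR structure to be extended across the discs bounded by the Hopf circles. The new assertion is that every embeddable structure arises in this way. We deduce it from the following version of Lempert's circular representation. Here $\mathbb B$ is the unit ball in $\bC^2$.

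\begin{theorem}\label{thm:riemann}
Let $X$ be a compact Stein domain with strictly pseudoconvex boundary diffeomorphic to $S^3$, and let $o$ be an interior point. There is a homeomorphism $\Psi:\overline{\mathbb B}\to X$ with $\Psi(0)=o$ such that
\begin{itemize}
\item[(i)] $\Psi$ lifts to a diffeomorphism, smooth up to the boundary, between the blow-ups at $0$ and at $o$;
\item[(ii)] for each $v\in S^3$, the map $\zeta\mapsto\Psi(\zeta v)$ is a holomorphic embedding of the closed unit disc.
\end{itemize}
\end{theorem}

In particular, the theorem applies to every strictly pseudoconvex domain in $\bC^2$ bounded by a smooth $3$-sphere. We record two consequences.

\begin{corollary}\label{cor}
\begin{itemize}
\item[(i)] Every strictly pseudoconvex CR $3$-sphere in $\bC^N$ is the image of a smooth embedding $F:S^3\to\bC^N$ of the form $F=c+\sum_{p>q}F_{p,q}$, with $c$ constant.
\item[(ii)] Up to diffeomorphism, every embeddable CR structure on $S^3$ is a $C^\infty$ limit of embeddable structures \eqref{eq:frame} with $\vf$ and $\psi$ polynomial in $z,w,\bar z,\bar w$.
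\end{itemize}
\end{corollary}

The discs in Theorem \ref{thm:riemann} come from a general result. Let $X$ be a compact connected complex surface with strictly pseudoconvex boundary $M$. A \emph{transverse fibration} is a smooth circle bundle $\pi:M\to\Sigma$, over a closed connected surface, whose fibers are transverse to $H$. A \emph{spanning disc} for $\pi$ is an embedded holomorphic disc $D\subset X$ such that $\partial D$ is a fiber and $D\cdot D=0$. The self-intersection number is computed by pushing $\partial D$ to a nearby fiber.

\begin{theorem}\label{thm:one-disc}
Suppose that $\pi$ has a spanning disc $D$ which meets every rational curve in $X$. Then there is a smooth fiber bundle $P:X\to\Sigma$ whose fibers are embedded holomorphic discs, one of which is $D$. Moreover, $P|_M=\pi\circ G$ for a diffeomorphism $G$ of $M$ isotopic to the identity.
\end{theorem}

This theorem also applies in higher genus. Let $L$ be a negatively curved holomorphic Hermitian line bundle of degree $-d$ over a compact Riemann surface $\Sigma$ of genus $g$. Let $B_L$ be its closed unit disc bundle, and let $M_L=\partial B_L$, with its standard oriented contact distribution $H_L$. We say that a CR structure on $M_L$ is \emph{in normal form} if it is induced by a positively oriented complex structure on $B_L$ for which the inclusion of each fiber is holomorphic. By Lemma \ref{lem:structure}, this again amounts to the vanishing of negative Fourier coefficients along the fibers.

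\begin{theorem}\label{thm:bundles}
\begin{itemize}
\item[(i)] Let $d>4g+5$. A positively oriented CR structure on $(M_L,H_L)$ is embeddable if and only if it is diffeomorphic to one in normal form.
\item[(ii)] Let $g\geq1$ and $d\geq 1$. Let $J_t$, $t\in[0,1]$, be a smooth family of complex structures on $B_L$ with strictly pseudoconvex boundary, with $J_0$ standard. Then the CR structure induced by $J_1$ is diffeomorphic to one in normal form.
\end{itemize}
\end{theorem}

\begin{remark}
We note two limitations.
\begin{itemize}
\item[(1)] The normal form is not unique, so it is not a slice in the sense of \cite{CE}. Nor do we claim that one can take $\psi=0$. That condition makes the circle action preserve $H$. It is tied to the regularity of the pluricomplex Green function, which can fail on strictly pseudoconvex domains \cite{BedDem}.
\item[(2)] Small embeddable deformations of the sphere embed in $\bC^2$ \cite{Lempert94}. We do not settle whether all embeddable structures on $S^3$ do.
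\end{itemize}
\end{remark}

Our method is filling by holomorphic discs, developed by Bedford and Gaveau \cite{BG}, Gromov \cite{Gromov} and Eliashberg \cite{El90}. In particular, the use of the characteristic foliation to prevent bubbling at the boundary is taken from \cite{El90}. Theorem \ref{thm:one-disc} is an analog, for surfaces with boundary, of McDuff's theorem on ruled symplectic manifolds \cite{McDuff}. Hind \cite{Hind} and Wendl \cite{Wendl} constructed related foliations on completions of fillings. For a normal form one needs more, namely that the leaves are discs which cut the given boundary transversally in the fibers of a circle bundle. We achieve this by sweeping discs along a finite sequence of families of totally real annuli, and changing the fibration after each sweep.

The paper has four further sections. Section \ref{sec:prelim} lists the known results that we use and expresses the normal form in coordinates. Section \ref{sec:sweep} contains the proof of Theorem \ref{thm:one-disc}. The sphere is treated in Section \ref{sec:sphere}, and general circle bundles in Section \ref{sec:bundles}.

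\section{Fillings of $3$-Dimensional CR Structures}\label{sec:prelim}

\subsection{Fillings}
Let $M$ be a compact connected strictly pseudoconvex CR $3$-manifold. A \emph{filling} of $M$ is a compact connected complex surface $X$ which has $M$ as its smooth, strictly pseudoconvex boundary. It is \emph{minimal} if it contains no $(-1)$-curve. We write $d^c\rho=-d\rho\circ J$ and use the following facts.
\begin{itemize}
\item[(F1)] $M$ is embeddable if and only if it has a filling, which may be taken minimal \cite{HL,BdM,Kohn}. A filling is the closure of a domain in a larger complex surface; see \cite{Lempert95}.
\item[(F2)] A filling has a defining function $\rho\leq0$, strictly plurisubharmonic near $M$, and a K\"ahler form $\omega$ equal to $dd^c\rho$ near $M$. Thus $\theta=d^c\rho|_M$ is a contact form and $\omega|_M=d\theta$.
\item[(F3)] A minimal filling has a small deformation which is Stein \cite{BdO}. If $M$ is diffeomorphic to $S^3$, then a minimal filling is diffeomorphic to the closed $4$-ball, and $(M,H)$ is contactomorphic to the standard sphere \cite{El90,El92}. In this case the minimal filling contains no compact curves, and so is Stein.
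\end{itemize}
For (F2), take $\rho$ plurisubharmonic on $X$, and strictly so off the exceptional curves. Then add to $dd^c\rho$ a small multiple of a curvature form that is positive near those curves and zero near $M$.

\subsection{Holomorphic discs}
Let $\Delta$ be the open unit disc. By a \emph{disc} we mean a smooth nonconstant map $u:(\Db,S^1)\to(X,M)$ that is holomorphic on $\Delta$. We identify an embedded disc with its image. The maximum principle and the Hopf lemma, applied to $\rho\circ u$, give
\begin{equation}\label{eq:hopf}
u(\Delta)\cap M=\emptyset,\qquad u\text{ is transverse to }M,\qquad u^*\theta>0\text{ on }S^1.
\end{equation}
For the same reason, nonconstant holomorphic spheres avoid $M$. We need three standard results.
\begin{itemize}
\item[(D1)] Two discs with disjoint boundaries have a nonnegative intersection number, which is zero only if they are disjoint. It is invariant under homotopies that keep the boundaries disjoint and in $M$. The same holds for a disc and a sphere.

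\item[(D2)] Let $A\subset M$ be a totally real surface. Let $u_n$ be discs of bounded area with boundaries in a compact subset of $A$. Then a subsequence converges to a stable map made of discs with boundary in $A$ and of spheres, and the total relative homotopy class is preserved. If the only nonconstant component is one disc, then the convergence is in $C^\infty(\Db)$ after reparametrization \cite[Theorem 1.1]{FZ}.

\item[(D3)] Let $u$ be an embedded disc with boundary in $A$. Let $N$ be its normal bundle, and let $\Lambda\subset N|_{S^1}$ be the image of $TA$. If $(N,\Lambda)$ has Maslov index zero, then the linearized boundary value problem at $u$ is surjective, with kernel of real dimension four. Three of these dimensions come from reparametrization. Hence, when the data depend smoothly on a parameter, the nearby solutions form a smooth manifold which submerses onto the parameter space \cite{Forstneric,HLS}, \cite[Appendix C]{MS}.
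\end{itemize}
In Section \ref{sec:bundles} we also use \eqref{eq:hopf}, (D2) and (D3) for smooth families of tame almost complex structures; see \cite{HLS,IS}.

\subsection{Complex structures with holomorphic fibers}
The next calculation goes back to \cite{Lempert92,Bland}. On $B_L$ we use local coordinates $(s,\zeta)$, where $s$ is a holomorphic coordinate on $\Sigma$ and $\zeta$ is the fiber coordinate of a smooth unitary frame. We put $T=i(\zeta\partial_\zeta-\bar\zeta\partial_{\bar\zeta})$.

\begin{lemma}\label{lem:structure}
A CR structure on $M_L$ is in normal form if and only if, in charts of this kind covering $\Sigma$, its $(0,1)$-space is spanned by
\begin{equation}\label{eq:mu-kappa}
\partial_{\bar s}+\mu\,\partial_s+\kappa\,T,
\end{equation}
where $|\mu|<1$, and $\mu$ and $\zeta\kappa$ extend holomorphically in $\zeta$ to $\Delta$.
\end{lemma}

\begin{proof}
Consider a positively oriented almost complex structure on $B_L$ for which the fiber inclusions are holomorphic. Its $(0,1)$-space is spanned by
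\begin{equation}\label{eq:mu-nu}
\partial_{\bar\zeta}\qquad\text{and}\qquad \partial_{\bar s}+\mu\,\partial_s+\nu\,\partial_\zeta
\end{equation}
for unique functions $\mu,\nu$ with $|\mu|<1$. The bracket of these fields is $\mu_{\bar\zeta}\partial_s+\nu_{\bar\zeta}\partial_\zeta$. So the structure is integrable exactly when $\mu$ and $\nu$ are holomorphic in $\zeta$. On $|\zeta|=1$ it induces \eqref{eq:mu-kappa} with $\nu=i\zeta\kappa$.

Conversely, extend $\mu$ and $i\zeta\kappa$ holomorphically. The extensions are smooth in all variables, and $|\mu|<1$ by the maximum principle. Then \eqref{eq:mu-nu} defines the required complex structure over each chart. These structures agree on overlaps, since they are determined by their boundary values.
\end{proof}

\begin{lemma}\label{lem:sufficient}
If $d\geq 1$ and $d>2g-2$, then every strictly pseudoconvex CR structure on $M_L$ in normal form is embeddable.
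\end{lemma}

\begin{proof}
For the extended complex structure, the boundary of $B_L$ is either strictly pseudoconvex or strictly pseudoconcave. In the first case (F1) applies. In the second case the contact structure is positive for the reversed orientation of $M_L$, for which the Euler number is $+d$. It is also transverse to the fibers, by \eqref{eq:mu-kappa}. But a circle bundle with a positive transverse contact structure has Euler number at most $2g-2$ if $g\geq1$, and negative if $g=0$ \cite[Th\'eor\`eme 1.1]{Giroux}. This excludes the second case.
\end{proof}

\section{Disc Fibrations from a Single Disc}\label{sec:sweep}

The goal of this section is Theorem \ref{thm:one-disc}. Fix a filling $X$, with $\omega$ and $\theta$ as in (F2), and a transverse fibration $\pi:M\to\Sigma$.

A \emph{disc fibration} over an open set $U\subset\Sigma$ is a smooth fiber bundle $P:W\to U$, with $W$ open in $X$, whose fibers are embedded discs and whose local trivializations can be chosen holomorphic on each fiber. We call the fibers \emph{leaves}. We say that $P$ \emph{fills} $\pi$ over $U$ if $\partial P^{-1}(b)=\pi^{-1}(b)$ for all $b\in U$.

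The idea of the proof is to enlarge $U$ one strip at a time. Over an arc with both ends in $U$ there lies a totally real annulus. The discs attached at one end move along the annulus without degenerating, until they become the discs attached at the other end. Their boundaries are in general not fibers of $\pi$, so we then replace $\pi$ by a new fibration.

\subsection{Rectangles}
A \emph{rectangle} is a smoothly embedded square $[-2,2]^2\subset\Sigma$, with coordinates $(x,y)$ and interior $R$. The distribution $H$ is a connection for $\pi$. Trivialize $\pi$ over $\{x=0\}$ and extend by parallel transport in the $x$-direction. This gives coordinates $(x,y,\vt)$, with $\vt\in\mathbb R/2\pi\mathbb Z$, in which
\[
\theta=\alpha\,d\vt+\alpha'\,dy,\qquad \alpha>0.
\]
For $|y|<2$, the annulus $A_y=\pi^{-1}\big((-2,2)\times\{y\}\big)$ is nowhere tangent to $H$, so it is totally real. By \eqref{eq:hopf}, $\vt$ has positive derivative along the boundary of any disc with boundary in $A_y$. That boundary therefore represents a positive multiple of the fiber class. If the multiple is one, the boundary is a graph $x=x(\vt)$, traversed once, and
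\begin{equation}\label{eq:length}
\int_{S^1}u^*\theta\leq2\pi\max\alpha .
\end{equation}
For such a disc $D$, we compute $D\cdot D$ by pushing the boundary along $\partial_y$, or equivalently along $\partial_x$.

We shall modify $\pi$ as follows. Let $\chi(y)$ be a cutoff function with values in $[0,1]$ and compact support in $(-2,2)$. Let $h(x,y,\vt)$ be smooth for $y$ near the support of $\chi$, with $\partial_xh>0$ and with $h=x$ near $x=\pm2$. Put
\begin{equation}\label{eq:modify}
\pi'=\big((1-\chi(y))\,x+\chi(y)\,h,\ y\big)
\end{equation}
over $R$, and $\pi'=\pi$ elsewhere. The first component of \eqref{eq:modify} has positive $x$-derivative. Hence $\pi'=\pi\circ G$ for a diffeomorphism $G$ isotopic to the identity. The new fibers are graphs in the annuli $A_y$, so $\pi'$ is again a transverse fibration.

\subsection{Three lemmas on discs}

\begin{lemma}\label{lem:local}
Let $D$ be an embedded disc whose boundary is a graph in $A_{y_0}$, and suppose $D\cdot D=0$. Then $D$ is a leaf of a disc fibration $Q$ over a connected open subset of $R$ such that $\partial Q^{-1}(x,y)$ is a graph in $A_y$ through the point $(x,y,0)$. On $M$ one has $Q=(h,y)$ with $\partial_xh>0$.
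\end{lemma}

\begin{proof}
The line bundle $\Lambda$ in (D3) is spanned by $\partial_x$, so its Maslov index is $2D\cdot D=0$. We may therefore trivialize $N$ holomorphically so that $\Lambda=\mathbb R$. By (D3), there is a smooth family $u_{a,y}$, for $(a,y)$ near $(0,y_0)$, of holomorphic maps with boundary in $A_y$, such that $u_{0,y_0}$ parametrizes $D$ and $\partial_au$ is not an infinitesimal reparametrization. These maps take values in $X$, because $D$ is transverse to $M$.

Let $\eta_1$ and $\eta_2$ be the normal components of $\partial_au$ and $\partial_yu$ at $(0,y_0)$. Both are holomorphic functions. The function $\eta_1$ is real on $S^1$ and not identically zero, so it is a nonzero real constant. Along the boundary, the map $TM/T(\partial D)\to N$ is an isomorphism, and it sends $TA_{y_0}$ onto $\Lambda$. Since $\partial_yu$ is tangent to $M$ and transverse to $A_{y_0}$, the harmonic function $\im\eta_2$ has no zero on $S^1$. It therefore has no zero on $\Db$.

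It follows that $(a,y,\zeta)\mapsto u_{a,y}(\zeta)$ has invertible differential along $\{(0,y_0)\}\times\Db$, where it is also injective. It sends boundary to boundary. After shrinking the parameter set, it is thus a diffeomorphism onto an open subset of $X$. The boundary circles are graphs which foliate an open subset of $M$. Each crosses $\{\vt=0\}$ once and transversally, so we may label the discs by these crossing points. This defines $Q$. The level curves of $h$ in $A_y$ are graphs, so $\partial_xh\neq0$. The sign is positive since $h(x,y,0)=x$.
\end{proof}

\begin{lemma}\label{lem:leaf}
Let $P:W\to U$ be a disc fibration, and let $D$ be an embedded disc that is disjoint from $P^{-1}(b)$ for a dense set of $b\in U$. If $D$ meets $W$, then $D$ is a leaf of $P$.
\end{lemma}

\begin{proof}
Since $W$ is open, $D$ meets some leaf at an interior point. If this intersection were isolated, it would have positive local index, and $D$ would meet all nearby leaves. This contradicts the hypothesis. Hence $D$ and that leaf share an open set. Their interiors are connected closed complex curves in $X\setminus M$, so they coincide.
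\end{proof}

\begin{lemma}\label{lem:hurwitz}
Suppose that embedded discs $u_n$ converge in $C^\infty(\Db)$ to a disc $u$ which is injective on $S^1$. Then $u$ is embedded.
\end{lemma}

\begin{proof}
Consider the analytic subset
\[
Y=\{(\zeta,\zeta'):\zeta\neq\zeta',\ u(\zeta)=u(\zeta')\}\cup\{(\zeta,\zeta):u'(\zeta)=0\}
\]
of $\Delta\times\Delta$. By \eqref{eq:hopf}, $u$ is an immersion along $S^1$ and $u^{-1}(M)=S^1$. Together with injectivity on $S^1$, this shows that $Y$ does not accumulate at the boundary of $\Delta\times\Delta$. So $Y$ is compact, and hence finite.

Near any of its points, $Y$ is the zero set of a holomorphic map to $\bC^2$. In a chart of $X$, this map is $u(\zeta)-u(\zeta')$ at a point off the diagonal, and $(u(\zeta)-u(\zeta'))/(\zeta-\zeta')$ at a point on it. An isolated zero of such a map has positive degree, and so persists under small perturbations. The corresponding maps for $u_n$ have no zeros. Therefore $Y$ is empty.
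\end{proof}

\subsection{Sweeping across a rectangle}

\begin{proposition}\label{prop:sweep}
Let $P:W\to U$ fill $\pi$ over a connected open set $U$, and suppose that every rational curve has positive intersection number with the leaves. Consider a rectangle with $\{1\leq|x|\leq2\}\subset U$. Then $P$ extends to a disc fibration which fills a modification \eqref{eq:modify} of $\pi$ over $U\cup\{(x,y)\in R:|y|<1\}$.
\end{proposition}

\begin{proof}
Let $L_y=P^{-1}(-\frac32,y)$. Call an embedded disc \emph{admissible at level $y$} if it is homotopic to $L_y$ through maps $(\Db,S^1)\to(X,A_y)$. The disc $L_y$ depends continuously on $y$, and an ambient isotopy carries the annuli to one another. So the homotopy condition is preserved along continuous families in which $y$ varies.

\emph{Step 1. Intersections.} Let $D$ be admissible at level $y$. Distinct leaves of $P$ are disjoint. By homotopy invariance, $D\cdot D=L_y\cdot L_{y'}=0$ for $y'\neq y$. In the same way, (D1) shows that $D$ is disjoint from every admissible disc at another level, and from every leaf of $P$ whose boundary avoids $A_y$. Lemma \ref{lem:leaf} now gives:
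\begin{equation}\label{eq:old}
\text{an admissible disc which meets $W$ is a leaf of $P$.}
\end{equation}

By Lemma \ref{lem:local}, each admissible disc is a leaf of a local disc fibration $Q$, all of whose leaves are admissible. Any other admissible disc avoids the leaves of $Q$ at all levels but one. By Lemma \ref{lem:leaf}, it is a leaf of $Q$ as soon as it meets the domain of $Q$. In particular, two admissible discs are either equal or disjoint.

\emph{Step 2. Every point of $A_y$ lies on an admissible disc.} The set of such points is nonempty, and it is open by Lemma \ref{lem:local}. We show that it is closed in $A_y$. Let $u_n$ be admissible at level $y$, and let $m_n\in u_n(S^1)$ converge to $m\in A_y$.

Suppose that infinitely many of the boundaries meet $\{|x|\geq1\}$. By \eqref{eq:old}, these discs are leaves of $P$ over points with $|x|\geq1$. They converge to the leaf through $m$, which is then admissible. We may therefore assume that all the boundaries lie in the compact set $A_y\cap\{|x|\leq1\}$.

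Since $\omega|_M=d\theta$, Stokes' theorem shows that
\[
\int_{\Db}u_n^*\omega-\int_{S^1}u_n^*\theta
\]
does not depend on $n$. By \eqref{eq:length} the areas are bounded, and (D2) gives a stable limit. The boundary classes of its nonconstant disc components are positive multiples of the fiber class, and their sum is the fiber class. So there is exactly one such component $u$, and its boundary is a graph.

Let $C_j$ be the nonconstant sphere components. Choose $y'\neq y$. Then
\[
0=L_y\cdot L_{y'}=u\cdot L_{y'}+\sum_j C_j\cdot L_{y'} .
\]
The first term on the right is nonnegative, and each term of the sum is positive. Hence there are no spheres, and $u_n\to u$ smoothly after reparametrization. By Lemma \ref{lem:hurwitz}, $u$ is embedded. It is therefore admissible, and it passes through $m$. Since $A_y$ is connected, Step 2 follows.

\emph{Step 3. The new fibration.} Label each admissible disc by the point $(x,y)$ at which its boundary crosses $\{\vt=0\}$. By Steps 1 and 2, each point of $R$ labels exactly one disc. The fibrations of Lemma \ref{lem:local} thus combine to a disc fibration $P_R$ over $R$. On $\pi^{-1}(R)$ we have $P_R=(h,y)$ with $\partial_xh>0$.

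By \eqref{eq:old}, $P_R^{-1}(b)=P^{-1}(b)$ for $b\in U\cap R$, and the other leaves of $P_R$ avoid $W$. In particular $h=x$ over $U\cap R$, which includes the region $|x|\geq1$. Define $\pi'$ by \eqref{eq:modify}, with $\chi=1$ on $[-1,1]$. Then $\pi'$ has the same fibers as $\pi$ over $U$, and it agrees with $P_R$ over $\{|y|<1\}$. Hence $P$ and the restriction of $P_R$ over $\{|y|<1\}$ together fill $\pi'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:one-disc}]
Take a rectangle centered at $\pi(\partial D)$, and let $Q$ and $h$ be given by Lemma \ref{lem:local}. Since $h=0$ on $\partial D$, there is $\delta\in(0,\frac12)$ such that $h$ is defined, with $|h|<1$, for $|x|,|y|\leq2\delta$. For $|y|\leq2\delta$, extend $h$ from $|x|\leq\delta$ to $|x|\leq2$ so that $\partial_xh>0$, and $h=x$ near $x=\pm2$. This can be done locally in $(y,\vt)$, and then globally by a partition of unity, because the conditions are convex. Apply \eqref{eq:modify} with $\chi$ supported in $(-2\delta,2\delta)$ and equal to $1$ on $[-\delta,\delta]$. The resulting transverse fibration is filled by $Q$ over a small open disc $U_0$ around $\pi(\partial D)$.

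Every point of $\Sigma$ is an interior point of an embedded arc with both ends in $U_0$. Thickening the arc gives a rectangle, centered at that point, with $\{1\leq|x|\leq2\}\subset U_0$. By compactness, the strips $\{|y|<1\}$ of finitely many such rectangles cover $\Sigma$. Apply Proposition \ref{prop:sweep} to these rectangles in turn, each time using the current fibration. At each stage the filled set is connected and $D$ is a leaf. So every rational curve has positive intersection number with the leaves, as required.

At the end we have a disc fibration $P:W\to\Sigma$. The set $W$ is open and compact, so $W=X$. Each modification composes the fibration with a diffeomorphism isotopic to the identity, which gives the last assertion.
\end{proof}

\section{Proof of Theorem \ref{thm:main} and Theorem \ref{thm:riemann}}\label{sec:sphere}

On the sphere, the first disc can be found in a small neighborhood of a boundary point.

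\begin{lemma}\label{lem:first}
Let $X$ be as in Theorem \ref{thm:riemann}. There is a transverse fibration $M\to S^2$, any two of whose fibers have linking number $+1$, such that some fiber bounds an embedded disc.
\end{lemma}

\begin{proof}
Near a boundary point there are holomorphic coordinates in which $X=\{\im w\geq|z|^2+O_3\}$. Here $O_3$ vanishes to weighted order three, where $z$ has weight one and $w$ has weight two. Rescale by $(z,w)\mapsto(z/\epsilon,w/\epsilon^2)$. As $\epsilon\to0$, the domains converge smoothly on compact sets to $\{\im w\geq|z|^2\}$. The line $w=i$ cuts the boundary of this limit transversally in a circle, and the Cayley transform takes that circle to a Hopf circle.

For small $\epsilon$, the line $w=i\epsilon^2$ therefore cuts out an embedded disc $D\subset X$ whose boundary is a transverse unknot of self-linking number $-1$. By (F3), we may identify $(M,H)$ with the standard cooriented contact sphere. There, transverse unknots with equal self-linking numbers are transversely isotopic \cite{El93}. A transverse isotopy extends to a contact isotopy \cite[Theorem 2.6.12]{Geiges}. So a contact isotopy carries the Hopf fibration to one having $\partial D$ as a fiber.
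\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:riemann}]
Let $D$ be as in Lemma \ref{lem:first}. Since $X$ is a $4$-ball, $D\cdot D$ is the linking number of two fibers, namely $1$. Blow up an interior point of $D$. The proper transform of $D$ has self-intersection zero. It meets the exceptional curve, which is the only compact curve in the blow-up. Theorem \ref{thm:one-disc} therefore fibers the blow-up by discs. Each leaf has intersection number $1$ with the exceptional curve, so it meets that curve once and transversally. It thus projects to an embedded disc in $X$.

One of these discs passes through the given point $o$. Its boundary is a fiber of a transverse fibration whose fibers still have linking number $1$. We may therefore repeat the argument with this disc, blowing up $o$ instead. We obtain a disc fibration $P$ of the blow-up $\widetilde X$ of $X$ at $o$, and the exceptional curve $E$ is a section of $P$.

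Choose a complex linear identification $T_oX=\bC^2$. This identifies $E$ with $\bC\mathbb P^1$, and its normal bundle with the tautological bundle $L$. Then $M_L=S^3$, and $B_L$ is the blow-up of $\overline{\mathbb B}$ at $0$. For $v\in S^3$, there is a unique holomorphic parametrization $f_v$ by $\Db$ of the leaf through $[v]\in E$ such that $f_v(0)=[v]$ and the normal component of $f_v'(0)$ is a positive multiple of $v$. In a local trivialization of $P$, the map $f_v$ is a M\"obius transformation depending smoothly on $v$. By uniqueness, $f_{e^{it}v}(\zeta)=f_v(e^{it}\zeta)$. Hence
\[
\widetilde\Psi:B_L\to\widetilde X,\qquad \widetilde\Psi([v],\zeta v)=f_v(\zeta),
\]
is a well-defined diffeomorphism. It is holomorphic on the fibers and equal to the identity on $\bC\mathbb P^1$. It descends to the required map $\Psi$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We first translate \eqref{eq:BE} into the coordinates of Lemma \ref{lem:structure}. Write $(z,w)=\zeta\,(1,s)/\sqrt{1+|s|^2}$. This chart omits one fiber, which is covered by a rotated chart, since the frame $Z_1,Z_{\oneb},T$ is $\mathrm{SU}(2)$-invariant. Applying $Z_{\oneb}$ to $s=w/z$, to $\bar s$ and to $\zeta=z/|z|$, we find on $S^3$ that
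\[
Z_{\oneb}=c\,\zeta^2(\partial_{\bar s}+\beta T),\qquad c=-(1+|s|^2),\qquad \beta=\frac{s}{2i(1+|s|^2)} .
\]
So the conjugate of \eqref{eq:frame} is $c\,\zeta^2$ times \eqref{eq:mu-kappa}, where
\begin{equation}\label{eq:dictionary}
\mu=\zeta^{-4}\,\overline\vf,\qquad \kappa=\beta+\bar\beta\mu+c^{-1}\zeta^{-2}\,\overline\psi .
\end{equation}
Along each fiber, the conjugate of $f_{p,q}$ is a multiple of $\zeta^{q-p}$. Also, $c$ and $\beta$ do not depend on $\zeta$. Thus \eqref{eq:BE} holds if and only if $\mu$ and $\kappa$ extend holomorphically in $\zeta$.

If \eqref{eq:BE} holds and $|\vf|<1$, then the structure is embeddable by Lemmas \ref{lem:structure} and \ref{lem:sufficient}, with $g=0$ and $d=1$.

Conversely, suppose that the structure is embeddable. By (F1) and (F3), it bounds a Stein domain $X$. Pull back the complex structure of $\widetilde X$ by the map $\widetilde\Psi$ constructed above. The fibers of $B_L$ are then holomorphic. So is the zero section, with its standard complex structure, and this also shows that the orientation is positive. The structure therefore has the form \eqref{eq:mu-nu}, with $\mu$ and $\nu$ holomorphic in $\zeta$ and
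\[
\mu(s,0)=\nu(s,0)=0 .
\]
Hence $\kappa=\nu/(i\zeta)$ is holomorphic in $\zeta$. By \eqref{eq:dictionary}, the boundary structure has the form \eqref{eq:frame}, with $|\vf|=|\mu|<1$, and it satisfies \eqref{eq:BE}. Finally, $\mu(s,0)=0$ says that $\vf_{p,p+4}=0$ for all $p$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
For (i), the coordinate functions extend holomorphically to the Stein filling $X$. Let $F$ be their composition with $\Psi$. Then $F(\zeta v)$ is holomorphic in $\zeta$, and its value at $\zeta=0$ does not depend on $v$. This gives the stated expansion.

For (ii), truncate the spherical harmonic expansions of $\vf$ and $\psi$. The truncations satisfy \eqref{eq:BE} and converge in $C^\infty$. The contact condition and the inequality $|\vf|<1$ are open, so Theorem \ref{thm:main} applies to all sufficiently high truncations.
\end{proof}

\section{Proof of Theorem \ref{thm:bundles}}\label{sec:bundles}

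On a general circle bundle a fiber need not be isotopic to a small unknot. We instead find the first disc by a continuity argument. Let $\pi_0:M_L\to\Sigma$ be the projection and $\theta_0$ the connection form, so that $H_L=\ker\theta_0$. In this section a \emph{spanning disc} means a spanning disc for the image of $\pi_0$ under some contact isotopy. The definition also makes sense for almost complex structures.

\begin{proposition}\label{prop:continuity}
Let $X$ be a compact $4$-manifold with boundary $M_L$, and let $J_t$, $t\in[0,1]$, be a smooth family of almost complex structures on $X$. Suppose that $J_0$ has a spanning disc $D$, and that for each $t$:
\begin{itemize}
\item[(a)] the boundary is strictly pseudoconvex, with oriented complex tangent bundle $H_L$;
\item[(b)] $J_t$ is tamed by a symplectic form whose restriction to $M_L$ is $d(f_t\theta_0)$ for some function $f_t>0$;
\item[(c)] if $S$ is the total class of a nonempty finite collection of nonconstant $J_t$-holomorphic spheres, then $S\cdot S+c_1(S)-2S\cdot D<0$.
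\end{itemize}
Then $J_1$ has a spanning disc, homotopic to $D$ relative to $M_L$.
\end{proposition}

We prove and use this only when $g\geq1$ or $d\geq2$, and we assume so from now on.

\begin{proof}
There is a simple closed curve $\gamma\subset\Sigma$ around which $\theta_0$ has trivial holonomy. If $d\geq2$, take the boundary of a disc enclosing the fraction $1/d$ of the total curvature. If $g\geq1$, move a nonseparating curve by a flow that preserves the curvature form and has nonzero flux through the curve. The holonomy angle then varies linearly with time, with nonzero slope.

The torus $A=\pi_0^{-1}(\gamma)$ is totally real. It has coordinates $(x,\vt)\in S^1\times S^1$ in which $\theta_0=d\vt$. After a contact isotopy we may assume that $\partial D$ is a fiber in $A$.

Let $u$ be a $J_t$-holomorphic disc whose boundary lies in $A$ and represents the fiber class. By \eqref{eq:hopf}, its boundary is a graph $x=x(\vt)$, and its singularities stay away from the boundary. The adjunction formula \cite[Appendix E]{MS} therefore applies, in the form
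\begin{equation}\label{eq:adjunction}
2\delta(u)=u\cdot u-c_1(u)+1 .
\end{equation}
Here $\delta(u)\geq0$, with equality exactly when $u$ is embedded. The number $u\cdot u$ is computed by pushing the boundary to a parallel torus, and $c_1(u)$ is half the Maslov index of $(u^*TX,TA)$. Both depend only on the class in $H_2(X,A)$. For $D$ they equal $0$ and $1$.

Let $I$ be the set of $t$ for which some embedded $J_t$-holomorphic disc is homotopic to $D$ relative to $A$. Then $0\in I$, and $I$ is open by (D3). Let $t_n\in I$ converge to $t$, with corresponding discs $u_n$. The symplectic form given by (b) at time $t$ tames $J_{t_n}$ for large $n$. Since
\[
\int_{S^1}u_n^*(f_t\theta_0)\leq2\pi\max f_t,
\]
Stokes' theorem bounds the areas, as in Proposition \ref{prop:sweep}. Pass to a stable limit. On the boundary of each nonconstant disc component, $\vt$ has positive degree, and these degrees sum to one. So there is exactly one such component $u$, and its boundary represents the fiber class.

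If $S$ is the total class of the spheres, then $[u]=[D]-S$. By \eqref{eq:adjunction},
\[
2\delta(u)=S\cdot S+c_1(S)-2S\cdot D .
\]
By (c) there are no nonconstant spheres, and then $\delta(u)=0$. Thus $t\in I$, and so $I=[0,1]$.

At $t=1$ the boundary is a graph in $A$ homotopic to a fiber. Linear interpolation within $A$ gives a transverse isotopy to a fiber, which preserves the framing. Extending it to a contact isotopy shows that the disc is a spanning disc.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:bundles}]
In both parts it suffices to find a spanning disc that meets all rational curves in the filling $X$. Indeed, Theorem \ref{thm:one-disc} then gives a disc fibration $P:X\to\Sigma$. Choose a smooth section of $P$ in the interior of $X$, and a Hermitian metric on the vertical tangent bundle along it. As in the proof of Theorem \ref{thm:riemann}, the Riemann maps of the leaves identify $X$ with the unit disc bundle of this line bundle, holomorphically on each fiber. Since $P|_{M_L}$ is isotopic to $\pi_0$, the line bundle is smoothly isomorphic to $L$, and the orientations agree. This is the normal form.

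For (ii), Gray's theorem lets us assume that all the $J_t$ have complex tangent bundle $H_L$ along the boundary. A fiber of $B_L$ is a spanning disc for $J_0$. Condition (b) follows from (F2). Since $\pi_2(B_L)=0$ and each $J_t$ is K\"ahler, there are no nonconstant holomorphic spheres. Proposition \ref{prop:continuity} now gives the required disc.

For (i), sufficiency is Lemma \ref{lem:sufficient}. For necessity, let $X$ be a minimal filling of the given structure. Take $\omega$ and $\theta=f\theta_0$ as in (F2).

\emph{Step 1. Closing up.} Choose $r_0>1+\max f$. Attach to $X$ the region $\{f\leq r\leq r_0\}$ of the symplectization $\big((0,\infty)\times M_L,\,d(r\theta_0)\big)$, and collapse the fibers of $\pi_0$ in $\{r=r_0\}$. We obtain a closed symplectic manifold $V$ containing a symplectic surface $C$ of genus $g$ with $C\cdot C=d$. The neighborhood $\{r\geq r_0-1\}$ of $C$ is the unit disc bundle in $L^{-1}$, with $r=r_0-|v|^2$. On it the symplectic form is K\"ahler for the standard complex structure.

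The complement $V\setminus C$ is diffeomorphic to the interior of $X$. By (F3) it carries a Stein structure, so it contains no embedded sphere of square $-1$ \cite{LM}. We now use K\"utle's symplectic version \cite{Kutle} of a theorem of Hartshorne, which for $g=0$ is contained in \cite{McDuff}. It states that if $C$ is a symplectic surface of genus $g$ in a closed symplectic $4$-manifold $V$, with $C\cdot C>4g+5$ and with no symplectic $(-1)$-sphere in its complement, then $V$ is a sphere bundle with symplectic fibers and $C$ is a section. Let $F$ be the fiber class. Then $F\cdot F=0$, $c_1(F)=2$ and $F\cdot C=1$, and $V\setminus C$ is a plane bundle over $\Sigma$.

\emph{Step 2. Spheres in $V\setminus C$.} Consider nonconstant spheres in $V\setminus C$ that are holomorphic for some compatible almost complex structure. If $g\geq1$ there are none, since $\pi_2(V\setminus C)=0$. If $g=0$, then $H_2(V\setminus C)$ is generated by $E=C-dF$, and
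\[
E\cdot E=-d,\qquad E\cdot F=1,\qquad c_1(E)=2-d .
\]
For a simple sphere of class $kE$, with $k\neq0$, the adjunction inequality reads $(1-k)(dk+2)\geq0$. Since $d>2$, this forces $k=1$. Any nonempty collection of spheres therefore has total class $S=kE$ with $k\geq1$. Thus, in every genus, such a class satisfies
\begin{equation}\label{eq:spheres}
S\cdot F>0,\qquad S\cdot S+c_1(S)-2S\cdot F<0;
\end{equation}
for $g=0$ the second expression equals $-dk(k+1)$.

\emph{Step 3. A first disc.} Choose a compatible almost complex structure $J_0$ on $V$ which is standard on $\{r\geq r_0-1\}$. The class $F$ has nonzero Gromov invariant, so it is represented by a stable $J_0$-holomorphic curve of genus zero \cite{McDuff,MS}. Since $F\cdot C=1$ and $C\cdot C>1$, positivity of intersections shows that exactly one nonconstant component meets $C$, and that it does so once and transversally. In particular this component is simple. If $S$ is the total class of the others, its adjunction formula reads
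\[
2\delta=S\cdot S+c_1(S)-2S\cdot F .
\]
By \eqref{eq:spheres}, the curve is a single embedded sphere.

For small $\epsilon$, this sphere meets $X_0=V\setminus\{r>r_0-\epsilon^2\}$ in an embedded disc $D$. Identify $\partial X_0$ with $M_L$. As $\epsilon\to0$, the circle $\partial D$ converges in $C^1$ to a fiber, so a small transverse isotopy takes it to a fiber. The small disc removed from the sphere has self-intersection zero for the fiber framing. Hence $D\cdot D=F\cdot F=0$, and $D$ is a spanning disc in $X_0$. Note also that $S\cdot D=S\cdot F$ for all $S\in H_2(X_0)$.

\emph{Step 4. Deformation.} Let $X_t\subset V\setminus C$ be the domain bounded by the graph of
\[
f_t=(1-t)(r_0-\epsilon^2)+tf,
\]
so that $X_1=X$. Choose a smooth family of compatible almost complex structures $J_t$ on $X_t$ which preserve $H_L$ along the boundary, beginning with $J_0$ and ending with the complex structure of $X$. This is possible because the space of choices at each point is contractible. Each boundary is strictly pseudoconvex, since it is of convex contact type and $J_t$ preserves its contact distribution.

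Identify the $X_t$ with $X$ by moving along the $r$-direction. Then conditions (a) and (b) of Proposition \ref{prop:continuity} hold, and (c) is the second inequality in \eqref{eq:spheres}. So $X$ has a spanning disc. By the first inequality in \eqref{eq:spheres}, this disc meets every rational curve in $X$. This completes the proof.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BedDem} E. Bedford and J.-P. Demailly, \emph{Two counterexamples concerning the pluri-complex Green function in $\bC^n$}, Indiana Univ. Math. J. \textbf{37} (1988), 865--867.

\bibitem{BG} E. Bedford and B. Gaveau, \emph{Envelopes of holomorphy of certain $2$-spheres in $\bC^2$}, Amer. J. Math. \textbf{105} (1983), 975--1009.

\bibitem{Bland} J. Bland, \emph{Contact geometry and CR structures on $S^3$}, Acta Math. \textbf{172} (1994), 1--49.

\bibitem{BD91} J. Bland and T. Duchamp, \emph{Moduli for pointed convex domains}, Invent. Math. \textbf{104} (1991), 61--112.

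\bibitem{BD11} J. Bland and T. Duchamp, \emph{The space of Cauchy-Riemann structures on 3-D compact contact manifolds}, J. Differential Geom. \textbf{88} (2011), 189--230.

\bibitem{BdO} F. Bogomolov and B. de Oliveira, \emph{Stein small deformations of strictly pseudoconvex surfaces}, Contemp. Math. \textbf{207} (1997), 25--41.

\bibitem{BdM} L. Boutet de Monvel, \emph{Int\'egration des \'equations de Cauchy-Riemann induites formelles}, S\'eminaire Goulaouic-Lions-Schwartz 1974--1975, Exp. 9.

\bibitem{BE} D. Burns and C. Epstein, \emph{Embeddability for three-dimensional CR-manifolds}, J. Amer. Math. Soc. \textbf{3} (1990), 809--841.

\bibitem{CE} S. Curry and P. Ebenfelt, \emph{Deformations and embeddings of three-dimensional strictly pseudoconvex CR manifolds}, arXiv:2007.00547.

\bibitem{El90} Y. Eliashberg, \emph{Filling by holomorphic discs and its applications}, London Math. Soc. Lecture Note Ser. \textbf{151} (1990), 45--67.

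\bibitem{El92} Y. Eliashberg, \emph{Contact $3$-manifolds twenty years since J. Martinet's work}, Ann. Inst. Fourier \textbf{42} (1992), 165--192.

\bibitem{El93} Y. Eliashberg, \emph{Legendrian and transversal knots in tight contact $3$-manifolds}, in Topological Methods in Modern Mathematics, Publish or Perish, 1993, 171--193.

\bibitem{Epstein} C. Epstein, \emph{CR-structures on three dimensional circle bundles}, Invent. Math. \textbf{109} (1992), 351--403.

\bibitem{Forstneric} F. Forstneri\v c, \emph{Analytic disks with boundaries in a maximal real submanifold of $\bC^2$}, Ann. Inst. Fourier \textbf{37} (1987), 1--44.

\bibitem{FZ} U. Frauenfelder and K. Zehmisch, \emph{Gromov compactness for holomorphic discs with totally real boundary conditions}, J. Fixed Point Theory Appl. \textbf{17} (2015), 521--540.

\bibitem{Geiges} H. Geiges, \emph{An Introduction to Contact Topology}, Cambridge Univ. Press, 2008.

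\bibitem{Giroux} E. Giroux, \emph{Structures de contact sur les vari\'et\'es fibr\'ees en cercles au-dessus d'une surface}, Comment. Math. Helv. \textbf{76} (2001), 218--262.

\bibitem{Gromov} M. Gromov, \emph{Pseudo holomorphic curves in symplectic manifolds}, Invent. Math. \textbf{82} (1985), 307--347.

\bibitem{HL} F. R. Harvey and H. B. Lawson, \emph{On boundaries of complex analytic varieties, I}, Ann. of Math. \textbf{102} (1975), 223--290.

\bibitem{Hind} R. Hind, \emph{Stein fillings of lens spaces}, Commun. Contemp. Math. \textbf{5} (2003), 967--982.

\bibitem{HLS} H. Hofer, V. Lizan and J.-C. Sikorav, \emph{On genericity for holomorphic curves in four-dimensional almost-complex manifolds}, J. Geom. Anal. \textbf{7} (1997), 149--159.

\bibitem{IS} S. Ivashkovich and V. Shevchishin, \emph{Reflection principle and $J$-complex curves with boundary on totally real immersions}, Commun. Contemp. Math. \textbf{4} (2002), 65--106.

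\bibitem{Kohn} J. J. Kohn, \emph{The range of the tangential Cauchy-Riemann operator}, Duke Math. J. \textbf{53} (1986), 525--545.

\bibitem{Kutle} F. K\"utle, \emph{Courbes symplectiques de haute auto-intersection dans les surfaces symplectiques}, Ph.D. thesis, Universit\'e de Nantes, 2021.

\bibitem{Lempert81} L. Lempert, \emph{La m\'etrique de Kobayashi et la repr\'esentation des domaines sur la boule}, Bull. Soc. Math. France \textbf{109} (1981), 427--474.

\bibitem{Lempert92} L. Lempert, \emph{On three-dimensional Cauchy-Riemann manifolds}, J. Amer. Math. Soc. \textbf{5} (1992), 923--969.

\bibitem{Lempert94} L. Lempert, \emph{Embeddings of three dimensional Cauchy-Riemann manifolds}, Math. Ann. \textbf{300} (1994), 1--15.

\bibitem{Lempert95} L. Lempert, \emph{Algebraic approximations in analytic geometry}, Invent. Math. \textbf{121} (1995), 335--353.

\bibitem{LM} P. Lisca and G. Mati\'c, \emph{Stein $4$-manifolds with boundary and contact structures}, Topology Appl. \textbf{88} (1998), 55--66.

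\bibitem{McDuff} D. McDuff, \emph{The structure of rational and ruled symplectic $4$-manifolds}, J. Amer. Math. Soc. \textbf{3} (1990), 679--712.

\bibitem{MS} D. McDuff and D. Salamon, \emph{$J$-holomorphic Curves and Symplectic Topology}, 2nd ed., Amer. Math. Soc., 2012.

\bibitem{Rossi} H. Rossi, \emph{Attaching analytic spaces to an analytic space along a pseudoconcave boundary}, Proc. Conf. Complex Analysis (Minneapolis, 1964), Springer, 1965, 242--256.

\bibitem{Wendl} C. Wendl, \emph{Strongly fillable contact manifolds and $J$-holomorphic foliations}, Duke Math. J. \textbf{151} (2010), 337--384.

\end{thebibliography}

\end{document}
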